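\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{openprob}{Open Problem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introprop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{construction}{Construction}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\FillRad}{\operatorname{FillRad}}
\newcommand{\res}{\mathbin{\llcorner}}

\title{The width of the unit ball in a Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unit ball of a finite-dimensional Banach space has
$k$-width at least $c(k)>0$, whatever the dimension of the space. For
$\ell^\infty(n)$ this solves a problem of Gromov. We also prove that a
closed Riemannian manifold of any dimension has filling radius at most
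$C(k)W_k^{1/k}$, where $W_k$ is its $k$-width. Both estimates come from a
deformation which shrinks all the cycles of a family in $\ell^\infty$ at the
same time.
\end{abstract}

\maketitle

Suppose that a space can be swept out by $k$-dimensional surfaces, all of
small volume. Does it follow that the space is small? Gromov showed in
\cite{G1} that it does, provided the meaning of small volume may depend on
the dimension $n$ of the space. His argument fills the surfaces with
$(k+1)$-chains, fills the differences of those with $(k+2)$-chains, and
continues up to dimension $n$, losing a constant at every step. In this paper
we remove the dependence on $n$. We do so first for the unit ball of a normed
space, and then for an arbitrary closed Riemannian manifold, whose size we
measure by its filling radius.

\vskip5pt
{\bf Widths of normed balls}

We use the notion of $k$-width from Guth's paper \cite{Gu}. A continuous
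family of $k$-cycles in an $n$-manifold $M$ sweeps out $M$ if the cycles can
be glued into a homologically non-trivial $n$-cycle. The $k$-width $W_k(M)$
is the infimum of the numbers $W$ for which $M$ is swept out by cycles of
volume at most $W$. When $M$ has a boundary, the cycles are relative. All our
results hold both with integer and with mod 2 coefficients.

In a normed space we measure $k$-volume by Hausdorff measure. The unit ball
of every $k$-dimensional subspace then has the same volume $\omega_k$ as the
Euclidean unit $k$-ball. The other usual definitions of volume agree with
this one up to a factor $C(k)$, so the choice does not matter for our lower
bounds.

Gromov raised the problem of estimating the $k$-width of the unit ball of
$\ell^\infty(n)$, and he showed that a bound independent of $n$ would have
consequences in Riemannian geometry. (See appendix 1 of \cite{G1}, and the
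open problems in \cite{Gu}.) Our first theorem gives such a bound, for every
norm.

\begin{introtheorem} For each $k\ge1$ there is a constant $c(k)>0$ such that
the unit ball $B$ of every normed space of finite dimension $n\ge k$
satisfies
$$c(k)\le W_k(B)\le\omega_k.$$
\end{introtheorem}

The upper bound comes from a family of parallel $k$-planes. For the Euclidean
ball, the lower bound follows from Almgren's work \cite{A2}. His theory turns
the width into the mass of a stationary varifold, and the monotonicity
formula bounds this mass from below. Comparing a general norm with its John
ellipsoid then gives $W_k(B)\ge c(k)n^{-k/2}$. To do better one has to manage
without the Euclidean monotonicity formula. For $k=1$ this is not a serious
matter, because a short connected curve has small diameter. For $k\ge2$, a
connected surface of small volume can reach all the way across the ball.

\vskip5pt
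{\bf Width and filling radius}

Let $M$ be a closed connected Riemannian $n$-manifold, oriented if the
coefficients are integers. Sending $x$ to the distance function $d(x,\cdot)$
embeds $M$ in $L^\infty(M)$. We write $\FillRad(M)$ for the infimum of the
numbers $r$ such that some non-zero class in $H_n(M)$ vanishes in the
$r$-neighborhood of $M$. With mod 2 coefficients this is the usual mod 2
filling radius. With integer coefficients it is the rational filling radius.

\begin{introtheorem} Let $M$ be a closed connected Riemannian manifold of
dimension $n\ge k$. Then
$$\FillRad(M)\le C(k)\,W_k(M)^{1/k},$$
where the constant depends only on $k$.
\end{introtheorem}

The proof applies without change to reversible Finsler metrics. The next two
estimates are consequences. They are versions of the systolic inequality and
of the Besicovitch inequality in which width takes the place of volume.

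\begin{introprop} Let $M$ be a closed aspherical Riemannian manifold of
dimension $n\ge k$, or a real projective space with any metric and with mod 2
coefficients. If every non-contractible loop in $M$ has length at least $s$,
then $W_k(M)\ge c(k)s^k$.
\end{introprop}

\begin{introprop} Let $g$ be any Riemannian metric on the $n$-cube, and let
$d_1\le\dots\le d_n$ be the distances between opposite faces. Then the
$k$-width of $g$ is at least $c(k)\,d_1\cdots d_k$.
\end{introprop}

For a Euclidean rectangle, and with $c(n)$ in place of $c(k)$, Proposition 2
is the lower bound in the first proposition of \cite{Gu}.

\vskip5pt
{\bf Shrinking a family of cycles}

All these results follow from one theorem about $\ell^\infty(N)$. It says
that a family of small cycles becomes homologically trivial in a small
neighborhood. A family $F$ of relative $k$-cycles in a pair $(X,A)$,
parametrized by a finite complex $P$, has a gluing homomorphism $G_F$ from
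$H_i(P)$ to $H_{k+i}(X,A)$. We recall the definition in Section 1.

\begin{introtheorem} Let $F$ be a family of relative $k$-cycles in $(X,A)$
with width less than $W$. Let $u:X\to\ell^\infty(N)$ be a 1-Lipschitz map,
with $N\ge k$. Put $R=C(k)W^{1/k}$, and let $X_R$ and $A_R$ be the open
$R$-neighborhoods of $u(X)$ and $u(A)$. Then for every $i$ the map
$$u_*\circ G_F:H_i(P)\to H_{k+i}(X_R,A_R)$$
is zero. The constant $C(k)$ does not depend on $N$, $X$ or $P$.
\end{introtheorem}

We do not fill the cycles one dimension at a time. Instead we deform all of
them until they are so small that the old argument applies, with whatever
constant it has. To deform a whole family, it is enough to find for each
surface a vector field that decreases its volume. Since this condition on the
vector field is convex, the choices can be joined by a partition of unity,
and nothing is lost when the family has many parameters.

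The first variation depends on the exact definition of volume, and here the
choice does matter. In Section 2 we define a volume $J$ on $\ell^\infty(N)$,
comparable to Hausdorff measure up to a factor $C(k)$. We write $\delta V(Y)$
for the first variation of $J(V)$ along a vector field $Y$. The main estimate
of the paper is the following.

\begin{introprop} (The first variation inequality) Let $V$ be a bounded
rectifiable $k$-dimensional surface in $\ell^\infty(N)$, with multiplicity at
least 1 and volume $J(V)=m>0$. Then there is a smooth compactly supported
vector field $Y$ with
$$\|Y\|_\infty\le C(k)\,m^{1/k},\qquad \operatorname{Lip}(Y)\le L(k,N),
\qquad \delta V(Y)\le -m/2.$$
\end{introprop}

Only the Lipschitz bound depends on $N$. It determines how many steps the
deformation takes. The distance that a point travels is determined by the
first bound.

Here is the idea of the proof. If there is no such vector field, then by
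duality the surface carries $N$ nearly closed flows, one for each coordinate.
Averaging these flows over a piece of the surface gives a matrix. The volume
$J$ is chosen so that every such average has rank at least $k$. On the other
hand, closed flows with a nearly constant average of rank $k$ cannot be
concentrated on a set of small $k$-dimensional size. So the average has to
change a definite amount each time we pass to much smaller pieces. A variance
argument shows that this cannot go on forever. That proves the inequality
with a constant depending on $N$.

To get rid of $N$ we use an alternative. If much of the surface is spread
thinly, we can cut out a piece that is a better counterexample. If not, most
of the surface is covered by $C(k)$ small balls. In that case the $N$
coordinates fall into $C(k)$ classes of nearly indistinguishable functions,
and the argument above works with one coordinate from each class.

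\vskip5pt
{\bf Related results and open questions}

The $n$-width of an $n$-manifold is its volume. So the case $k=n$ of Theorem
2 is the following result from \cite{G1}.

\begin{reftheorem} (Gromov) A closed Riemannian $n$-manifold $M$ satisfies
$\FillRad(M)\le C(n)\operatorname{Vol}(M)^{1/n}$.
\end{reftheorem}

\noindent With a constant depending on $n$, Theorem 2 follows from the
filling argument of \cite{G1}. Nabutovsky, Rotman and Sabourau \cite{NRS}
compare the filling radius with sweepouts by curves, and with
higher-dimensional sweepouts by way of homological filling functions.

For the Euclidean volume, bounds independent of the dimension are known in
several settings, including Gromov's waist theorem for the sphere \cite{G2}
and the following theorem from \cite{K}.

\begin{reftheorem} (Klartag) Every continuous map from the open unit cube in
$\R^n$ to $\R^{n-k}$ has a fiber whose Euclidean $k$-dimensional Minkowski
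content is at least 1.
\end{reftheorem}

\noindent This does not give Theorem 1 for the cube, since on a diagonal
$k$-plane the Euclidean volume exceeds the $\ell^\infty$ volume by a factor
of order $n^{k/2}$. One might also try to map the sphere of $\ell^\infty(n)$
to the round sphere with non-zero degree and a uniform Lipschitz constant.
Cheng, Cheng and Wang \cite{CCW} prove lower bounds for the Lipschitz
constants of such maps which grow with $n$.

Our proof borrows several ideas. Deforming a family by a partition of unity
of vector fields, and interpolating between cycles by cutting and pasting,
are methods of Almgren and Pitts \cite{A2,P}. The volume $J$ is a smoothed
form of the inscribed Riemannian volume \cite{I}, written in the dual form of
Kiefer and Wolfowitz \cite{KW}. The trace estimate in Section 3 is in the
spirit of Burago and Ivanov \cite{BI}, and the stopping rule for balls is
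modeled on Gromov's in \cite{G1}.

Proposition 3 is an anisotropic relative of the Michael--Simon inequality
\cite{MS}. In a fixed dimension this subject has been studied a good deal,
and what we claim as new is the independence of $N$. The condition that
averages have rank at least $k$ is part of the atomic condition of De
Philippis, De Rosa and Ghiraldin \cite{DDG}. The use of singular integrals
goes back to Allard \cite{Al} and to De Philippis and Rindler \cite{DR}. The
principle that concentration forces averages to lose rank is the subject of
Gennaioli and Rindler's paper \cite{GR}. See also De Philippis and Pigati
\cite{DP}.

Our constants are very poor, which suggests the first of two questions.

\begin{openprob} How does the best constant in Theorem 1 depend on $k$? In
particular, is it at least $C^{-k}\omega_k$?
\end{openprob}

\begin{openprob} Suppose that a closed Riemannian $n$-manifold has a
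continuous map to $\R^{n-k}$ all of whose fibers have $k$-dimensional
Hausdorff measure at most 1. Is its Uryson $(n-1)$-width at most $C(k)$?
\end{openprob}

\vskip5pt
{\bf The plan of the paper}

Section 1 recalls the definition of width and deduces Theorems 1 and 2 and
Propositions 1 and 2 from Theorem 3. Section 2 defines the volume $J$ and
computes its first variation. Section 3 proves the first variation
inequality. Section 4 applies it to families of cycles and proves Theorem 3.
Section 5 is an appendix containing a lemma about singular integrals.

Constants written $c(k)$ and $C(k)$ are positive, depend only on $k$, and
need not be the same at each appearance. In $\ell^\infty(N)$ we write
$\|\cdot\|$ for the sup norm and $B(x,r)$ for the closed ball, which is a
cube.

\section{Families of cycles and the filling radius}

Our definitions are those of \cite[Section 1]{Gu}, which rest on the work of
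Almgren \cite{A1} and Fleming \cite{Fl}. For rectifiable chains and slicing
we refer to \cite[Chapter 4]{Fe}. The coefficient group, $\Z$ or $\Z_2$, is
fixed throughout.

By a pair $(X,A)$ we mean two compact Lipschitz neighborhood retracts
$A\subset X$ in a Euclidean space, together with a metric on $X$ which is
bilipschitz to the Euclidean one. The set $A$ may be empty. The volume $|C|$
of a Lipschitz chain in $X$ is the Hausdorff measure of the part outside $A$,
counted with multiplicity. The flat norm of $C$ is the infimum of
$|C-\partial D|+|D|$ over Lipschitz chains $D$. Completing in this norm gives
the relative flat chains. Every rectifiable chain defines a flat chain, whose
flat norm is at most a constant times its volume, and the boundary operator
is bounded in the flat norm. The mass of a flat chain is the smallest limit
of the volumes of Lipschitz chains converging to it.

A family of $k$-cycles is a map $F$ from a finite simplicial complex $P$ to
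the relative flat $k$-cycles which is continuous in the flat norm. Its width
is the supremum of the masses of the cycles $F(y)$. To define the gluing
homomorphism
$$G_F:H_i(P)\to H_{k+i}(X,A),$$
one subdivides $P$ finely, assigns to each vertex $v$ a Lipschitz cycle close
to $F(v)$, and extends this assignment to a chain map by using the
isoperimetric inequality to choose small fillings. Once the approximations
are close enough, the result does not depend on the choices. We need three
standard properties.

\begin{enumerate}
\item[(G1)] $G_F$ is natural under Lipschitz maps of pairs.
\item[(G2)] Homotopic families have the same gluing homomorphism.
\item[(G3)] There is a number $\delta_0>0$, depending only on $(X,A)$, $k$
and $\dim P$, such that $G_F=0$ whenever every $F(y)$ has flat norm less than
$\delta_0$.
\end{enumerate}

\noindent The last one holds because the zero chain map is then an allowed
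choice. A family sweeps out an $n$-manifold $M$ if $G_F$ takes a non-zero
value in $H_n(M,\partial M)$, and $W_k(M)$ is the infimum of the widths of
such families.

We now assume Theorem 3 and prove Theorem 1.

\proof The $k$-planes parallel to a fixed subspace sweep out $B$. By Brunn's
theorem the central section is the largest, and it has volume $\omega_k$.

For the lower bound, suppose that $B$ is swept out by a family of width less
than $W$. Using finitely many linear functionals, we choose a linear map $u$
from our normed space to some $\ell^\infty(N)$ with
$\frac12\|x\|\le\|u(x)\|\le\|x\|$. Let $R=C(k)W^{1/k}$ be the radius in
Theorem 3. We claim that $R>1/4$.

Suppose that $R\le1/4$. The set $B_R$ is the union of the open balls of
radius $R$ around the points $u(x)$, for $x\in B$. Take a partition of unity
$\phi_x$ subordinate to this cover, and define $\rho:B_R\to B$ by
$\rho(t)=\sum\phi_x(t)x$. If $\|t-u(x)\|<R$ and $\phi_{x'}(t)>0$, then
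$\|x-x'\|<4R$. Therefore $\|\rho(t)-x\|<1$. So $\rho$ maps $(\partial B)_R$
into $B\setminus\{0\}$, and $\rho\circ u$ is linearly homotopic to the
inclusion $(B,\partial B)\to(B,B\setminus\{0\})$. It follows that $u_*$ is
injective on $H_n(B,\partial B)$, which contradicts Theorem 3. \endproof

Next we prove Theorem 2.

\proof Suppose that $M$ is swept out by a family of width less than $W$.
Choose an $\epsilon$-dense set $z_1,\dots,z_N$ in $M$ with $N\ge k$, and put
$u(x)=(d(x,z_i))_{i}$. By Theorem 3, some non-zero class of $H_n(M)$ vanishes
in the $R$-neighborhood of $u(M)$. Define $E:\ell^\infty(N)\to L^\infty(M)$
by
$$E(t)(z)=\min_i\,(t_i+d(z_i,z)).$$
This map is 1-Lipschitz, and $d(x,z)\le E(u(x))(z)\le d(x,z)+2\epsilon$.
Hence the same class vanishes in the $(R+2\epsilon)$-neighborhood of $M$ in
$L^\infty(M)$. \endproof

Proposition 1 follows from Theorem 2 and Gromov's inequality
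$s\le6\FillRad(M)$. This inequality holds whenever $H_n(M)$ injects into the
homology of $\pi_1(M)$; see \cite[1.2.B]{G1}.

To prove Proposition 2, number the coordinates so that $d_i$ is the distance
between the faces $x_i=0$ and $x_i=1$. Let $f_i$ be the minimum of 1 and
$d_i^{-1}$ times the distance to the face $x_i=0$. The map
$f=(f_1,\dots,f_n)$ takes each face of the cube into itself, so it has degree
1. On a $k$-dimensional surface, Hadamard's inequality bounds every
$k\times k$ minor of $df$ by $(d_1\cdots d_k)^{-1}$. By Lemma 2.1 below, if
we give the target the sup norm, then $f$ multiplies $k$-volumes by at most
$C(k)(d_1\cdots d_k)^{-1}$. The target is a ball of radius $1/2$ in
$\ell^\infty(n)$, so the result follows from (G1) and Theorem 1.

\section{A volume adapted to the sup norm}

Let $l=(l_1,\dots,l_N):\R^k\to\ell^\infty(N)$ be an injective linear map. To
define a volume, we have to say by what factor $l$ multiplies Lebesgue
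measure. Roughly speaking, we take the largest volume coming from a Euclidean
metric $\sum\lambda_i\,dx_i^2$ with $\sum\lambda_i=k$. We add a small extra
factor to make the maximum smooth.

Fix $\beta>0$ so small that $N\beta\le1/4$ and $\beta^{N\beta}\ge1/4$. For
positive numbers $\lambda_1,\dots,\lambda_N$, let $g_\lambda$ be the inner
product $\sum\lambda_i\,l_i\otimes l_i$ on $\R^k$. We define
\begin{equation}\label{defJ}
J(l)^2=\max\Big\{\det(g_\lambda)\prod_i\lambda_i^{\beta}\ :\
\lambda_i>0,\ \sum_i\lambda_i=k+N\beta\Big\}.
\end{equation}
A linear change of variables in $\R^k$ multiplies $J(l)$ by the absolute
value of its determinant. So $J$ defines a measure on each $k$-plane.

\begin{lemma} The following three numbers agree up to a factor $C(k)$: the
number $J(l)$, the largest absolute value of a $k\times k$ minor of $l$, and
the factor by which $l$ multiplies Hausdorff measure.
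\end{lemma}

\proof Let $\Delta$ be the largest absolute value of a minor, attained on a
set of indices $I$. By Cramer's rule, each $l_j$ is a combination of the
$l_i$ with $i\in I$, with coefficients in $[-1,1]$. So the set
$\{t:\|l(t)\|\le1\}$ lies in the parallelepiped $\{|l_i|\le1,\ i\in I\}$, and
it contains that parallelepiped scaled by $1/k$. The parallelepiped has
volume $2^k/\Delta$. This compares $\Delta$ with Hausdorff measure.

The Cauchy--Binet formula gives $\det g_\lambda\le(k+1)^k\Delta^2$, and
$\prod\lambda_i^\beta\le k+1$. In the other direction, take
$\lambda_i=1+\beta$ for $i\in I$ and $\lambda_i=\beta$ otherwise. This gives
$J(l)^2\ge\Delta^2/4$. \endproof

\begin{lemma} The function $J(l)$ is smooth. To each $k$-plane $T$ we can
associate numbers $\lambda_i>0$ and vectors $v_i\in T$, for $1\le i\le N$,
which depend continuously on $T$ and have the following properties. If $l$
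has image $T$ and $H$ is an $N\times N$ matrix, then
$$\frac{d}{dt}\Big|_{t=0}\log J\big((I+tH)l\big)=\sum_i\lambda_i\,(Hv_i)_i.$$
Moreover,
\begin{enumerate}
\item[(a)] $\sum_i\lambda_i\le k+1/4$, and $\|v_i\|\le1$ for each $i$;
\item[(b)] $\sum_i\lambda_i\,(v_i)_i=k$;
\item[(c)] $\sum_i\lambda_i\,(v_i)_j^2\le1$ for each $j$.
\end{enumerate}
\end{lemma}

\proof The function $\log\det g_\lambda+\beta\sum\log\lambda_i$ has negative
definite Hessian in $\lambda$, and it tends to $-\infty$ at the boundary of
the simplex in \eqref{defJ}. So there is a unique maximizer $\lambda$, which
is smooth in $l$ and depends only on $T$. We use this $\lambda$, and we write
$\langle\ ,\ \rangle$ and $|\cdot|$ for the inner product and norm that
$g_\lambda$ induces on covectors. The definition of $g_\lambda$ gives
$$\sum_i\lambda_i|l_i|^2=k,\qquad
\sum_i\lambda_i\langle l_i,l_j\rangle^2=|l_j|^2.$$
At the maximum, $|l_i|^2+\beta/\lambda_i$ is independent of $i$. Multiplying
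by $\lambda_i$ and summing, we see that its value is 1. In particular
$|l_i|\le1$.

Let $v_i$ be the image under $l$ of the vector dual to $l_i$. Then
$(v_i)_j=\langle l_i,l_j\rangle$, and (a), (b) and (c) follow. Since
$\lambda$ is a critical point, we may hold it fixed when we differentiate
$\log J$. The derivative is
$\sum_i\lambda_i\langle l_i,\sum_jH_{ij}l_j\rangle$, as claimed. \endproof

A \emph{weighted surface} $V$ is a bounded, countably $k$-rectifiable Borel
set together with a positive weight function. Integrating the weight against
the volume $J$ of the tangent planes gives a measure $\mu_V$. We always
assume that its total mass $J(V)$ is finite. A diffeomorphism acts on
weighted surfaces by moving the set and carrying the weight along. A
rectifiable chain gives a weighted surface, whose weight is the absolute
value of the multiplicity.

By Lemma 2.1, a $\Lambda$-Lipschitz diffeomorphism multiplies $J(V)$ by at
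most $C(k)\Lambda^k$. By \eqref{defJ}, a diffeomorphism whose derivative is
diagonal with entries in $(0,1]$ does not increase $J(V)$.

At almost every point of $V$, we let $\lambda_i$ and $v_i$ be the data of
Lemma 2.2 for the tangent plane. The first variation along a vector field
$Y=(Y_1,\dots,Y_N)$ is
\begin{equation}\label{firstvar}
\delta V(Y)=\sum_i\int\lambda_i\,dY_i(v_i)\,d\mu_V.
\end{equation}
The field $Y$ is $L$-Lipschitz exactly when each covector $dY_i$ has
$\ell^1$ norm at most $L$. In that case $|\delta V(Y)|\le(k+1)LJ(V)$. Because
$J$ is smooth and the Grassmannian is compact, for $0\le\tau L\le1/2$ we have
\begin{equation}\label{taylor}
J\big((\mathrm{id}+\tau Y)V\big)\le J(V)+\tau\,\delta V(Y)
+C(k,N)\,\tau^2L^2J(V).
\end{equation}

\section{The first variation inequality}

This section contains the proof of Proposition 3. We fix a weighted surface
$V$ with weight at least 1, and we write $\mu=\mu_V$.

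If $S$ is a finite measure with values in $\R^N$, we write $|S|$ for its
total variation with respect to the sup norm, and $S(d\varphi)$ for its
pairing with the differential of a function. If there is a finite signed
measure $f$ with $S(d\varphi)=\int\varphi\,df$ for all
$\varphi\in C_c^\infty$, we call $f$ the boundary $\partial S$. The same
identity then holds for every smooth $\varphi$ which is bounded and has
bounded derivative. The total mass of a measure $f$ is written $\|f\|$.

Let $T_i=\lambda_iv_i\,\mu$, so that $\delta V(Y)=\sum_iT_i(dY_i)$. Suppose
that no vector field with $\|Y\|_\infty\le R$ and
$\operatorname{Lip}(Y)\le L$ satisfies $\delta V(Y)\le-J(V)/2$. Here we use
the special feature of $\ell^\infty$: the components $Y_i$ can be chosen
independently of one another. Let $\sigma_i$ be the supremum of
$T_i(d\varphi)$ over $\varphi\in C_c^\infty$ with $|\varphi|\le R$ and
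$\|d\varphi\|_{\ell^1}\le L$. Then $\sum\sigma_i\le J(V)/2$.

The map $\varphi\mapsto(\varphi/R,\,d\varphi/L)$ embeds the test functions in
$C_0(\R^N)\times C_0(\R^N,\ell^1)$. By the Hahn--Banach and Riesz theorems,
there are a signed measure $f_i$ and a vector measure $e_i$ such that
$T_i(d\varphi)=\int\varphi\,df_i+e_i(d\varphi)$ and
$R\|f_i\|+L\|e_i\|\le\sigma_i$. Put $S_i=T_i-e_i$ and $e=\sum_i|e_i|$. Then
\begin{equation}\label{dual}
\sum_i\|\partial S_i\|\le J(V)/R,\qquad e(\R^N)\le J(V)/L.
\end{equation}
We think of the $S_i$ as nearly closed flows and of $e$ as an error.

For a Borel set $E$ we put $b(E)=\sum_i\|\partial(S_i\res E)\|$, which may be
infinite. We call $E$ an \emph{$(\iota,\epsilon)$-piece} if $\mu(E)>0$ and
$$b(E)\le\iota\,\mu(E)^{\frac{k-1}{k}},\qquad e(E)\le\epsilon\,\mu(E).$$
By \eqref{dual}, the whole space is a $(J(V)^{1/k}/R,\ 1/L)$-piece. We have
to show that there are no pieces with $\iota$ small in terms of $k$ and
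$\epsilon$ small in terms of $k$ and $N$.

A \emph{labeling} is a partition of the indices $1,\dots,N$ into classes
$\alpha=1,\dots,q$, together with one chosen index $j(\alpha)$ in each class.
It determines a $q\times q$ matrix at almost every point of $V$, namely
$$\Pi_{\alpha\alpha'}=\sum_{i\in\alpha}\lambda_i\,(v_i)_{j(\alpha')}.$$
We write $\Pi(E)$ for the average of this matrix over $E$ with respect to
$\mu$. The proposition follows from two lemmas.

\begin{lemma} For each $q$ there are positive numbers $\iota_q$ and
$\epsilon_q$, depending only on $k$ and $q$, with the following property. For
any labeling with at most $q$ classes, every $(\iota_q,\epsilon_q)$-piece $E$
has $\tr\Pi(E)<k-1/8$.
\end{lemma}

\begin{lemma} There are numbers $\iota_*,\epsilon_*,\theta_*\in(0,1)$,
depending only on $k$, with the following property. If $\iota\le\iota_*$ and
$\epsilon\le\epsilon_*$, then every $(\iota,\epsilon)$-piece contains an
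$(\iota/2,\,3\epsilon/\theta_*)$-piece.
\end{lemma}

Granting these, we prove Proposition 3.

\proof Choose $j\ge0$ with $2^{-j}\iota_*\le\iota_N$. Put
$$R=J(V)^{1/k}/\iota_*,\qquad
1/L=(\theta_*/3)^j\min(\epsilon_*,\epsilon_N).$$
If the required vector field does not exist, then $\R^N$ is an
$(\iota_*,1/L)$-piece. Applying Lemma 3.2 $j$ times, we find an
$(\iota_N,\epsilon_N)$-piece $E$. Now use the labeling in which every index
is its own class. By Lemma 2.2(b) we have $\tr\Pi(E)=k$. This contradicts
Lemma 3.1. \endproof

Both lemmas rely on a way of cutting a piece into smaller ones. No constant
in it depends on $N$.

\begin{lemma} There are constants $\eta_0>0$ and $C_1$, depending only on
$k$, with the following property. Let $E$ be an $(\iota,\epsilon)$-piece with
$\epsilon\le1$. Put $m=\mu(E)$ and $\nu=(\mu+e)\res E$. Let
$0<\eta\le\eta_0$, and let $s>0$ satisfy $s\,b(E)\le m$. Call a point
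$x\in E$ \emph{sparse} if $\nu(B(x,6s))\le\eta s^k$.

Then there are countably many disjoint Borel sets
$E_j\subset E\cap B(x_j,6r_j)$ which cover $\mu$-almost every sparse point,
such that:
\begin{enumerate}
\item $\sum_jr_j^k\le2m/\eta$;
\item for any $\theta>0$, every collection of the $E_j$ with total
$\mu$-measure at least $\theta m$ includes a
$(C_1\eta^{1/k}/\theta,\ 3\epsilon/\theta)$-piece.
\end{enumerate}
\end{lemma}

\proof The surface is rectifiable and its weight is at least 1. So for
$\mu$-almost every $x\in E$, the ratio $\mu(E\cap B(x,r))/r^k$ has a limit as
$r\to0$, and this limit is at least the $J$-volume of the unit ball in the
tangent plane. By Lemma 2.1 it is at least $2\eta_0$, for some
$\eta_0=\eta_0(k)>0$.

For each sparse point of this kind, let $r(x)$ be the largest $r\le s$ with
$\nu(B(x,r))\ge\eta r^k$. Then
\begin{equation}\label{doubling}
\nu(B(x,6r(x)))\le6^k\eta\,r(x)^k.
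\end{equation}
If $6r(x)\le s$ this follows from maximality, and otherwise it follows
because $x$ is sparse. By the Vitali covering lemma, there are disjoint balls
$B(x_j,r_j)$, with $r_j=r(x_j)$, such that the balls $B(x_j,5r_j)$ cover all
these points. Disjointness gives $\eta\sum r_j^k\le\nu(E)\le2m$, which is
(1). We number the balls so that $r_1\ge r_2\ge\cdots$.

Put $E^1=E$. We will choose radii $t_j\in[5r_j,6r_j]$ one after another, and
define $E_j=E^j\cap B(x_j,t_j)$ and $E^{j+1}=E^j\setminus E_j$. For almost
every $t$, the boundary of $S_i\res(E^j\cap B(x_j,t))$ is the restriction of
$\partial(S_i\res E^j)$ to the ball plus a slice. The mass of the slice is at
most $\frac{d}{dt}|S_i|(E^j\cap B(x_j,t))$, because the distance from $x_j$
is 1-Lipschitz. By Lemma 2.2(a) we have $\sum_i|S_i|\le(k+1)(\mu+e)$. So by
\eqref{doubling} we can choose $t_j$ such that the total mass $s_j$ of the
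$N$ slices satisfies
$$r_js_j\le(k+1)6^k\eta\,r_j^k.$$

Let $a_j$ be the mass of $\sum_i|\partial(S_i\res E^j)|$ in $B(x_j,t_j)$.
Then
$$b(E_j)\le a_j+s_j,\qquad b(E^{j+1})\le b(E^j)-a_j+s_j.$$
Hence $b(E_j)\le b(E^j)-b(E^{j+1})+2s_j$. We multiply by $r_j$ and sum. Since
the $r_j$ decrease, summation by parts gives
$$\sum_jr_j\,b(E_j)\le r_1b(E)+2\sum_jr_js_j\le C_2m,$$
where $C_2$ depends only on $k$. Also $\sum_je(E_j)\le\epsilon m$.

The sets with $r_jb(E_j)>3C_2\mu(E_j)/\theta$ have total measure at most
$\theta m/3$, and so do the sets with $e(E_j)>3\epsilon\mu(E_j)/\theta$. So a
collection with total measure at least $\theta m$ includes a set of positive
measure which is of neither kind. By \eqref{doubling} this set has
$\mu(E_j)^{1/k}\le6\eta^{1/k}r_j$. Therefore
$b(E_j)\le18C_2\eta^{1/k}\theta^{-1}\mu(E_j)^{(k-1)/k}$, which proves (2).
\endproof

We turn to the proof of Lemma 3.1.

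\proof It is enough to treat labelings with exactly $q$ classes. In this
proof, $C$ denotes a constant depending only on $k$ and $q$.

We begin with the rank of the averages. Let $\mathcal K$ be the set of
$q\times q$ matrices $\Pi$ for which there are non-negative numbers
$w_\alpha$ and $z_{\alpha\alpha'}$ with
$$\sum_\alpha w_\alpha\le k+\tfrac14,\qquad
\sum_\alpha z_{\alpha\alpha'}\le1\ \text{ for each }\alpha',\qquad
\Pi_{\alpha\alpha'}^2\le w_\alpha z_{\alpha\alpha'}.$$
These conditions are convex in $(\Pi,w,z)$, so $\mathcal K$ is a compact
convex set. Our matrix lies in $\mathcal K$ at almost every point: take
$w_\alpha=\sum_{i\in\alpha}\lambda_i$ and
$z_{\alpha\alpha'}=\sum_{i\in\alpha}\lambda_i(v_i)_{j(\alpha')}^2$, and use
Lemma 2.2 and the Cauchy--Schwarz inequality. So every average $\Pi(E)$ lies
in $\mathcal K$.

Suppose that $\Pi\in\mathcal K$ has rank at most $k-1$. Its rows with
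$w_\alpha=0$ vanish. On the remaining indices, form the matrix with entries
$w_\alpha^{-1/2}\Pi_{\alpha\alpha'}w_{\alpha'}^{1/2}$. It has the same trace
as $\Pi$ and rank at most $k-1$, and the sum of the squares of its entries is
at most $k+1/4$. Therefore
$$\tr\Pi\le\sqrt{(k-1)(k+\tfrac14)}\le k-\tfrac38.$$
By compactness, for each $\Pi\in\mathcal K$ with $\tr\Pi\ge k-1/4$ there are
a $k\times q$ matrix $\Gamma$ and a $q\times k$ matrix $\Gamma'$ with
\begin{equation}\label{rank}
\Gamma\,\Pi\,\Gamma'=I,\qquad|\Gamma|+|\Gamma'|\le C.
\end{equation}
Here $|\cdot|$ is the Hilbert--Schmidt norm.

Choose $\gamma>0$ such that $\gamma|\Pi|^2\le1/8$ on $\mathcal K$, and put
$$Q(E)=\tr\Pi(E)+\gamma|\Pi(E)|^2.$$
We make the following claim. There is a number $c=c(k,q)>0$ such that for all
$\iota',\epsilon'>0$ there are $\iota,\epsilon>0$, depending only on $k$,
$q$, $\iota'$ and $\epsilon'$, for which every $(\iota,\epsilon)$-piece $E$
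with $Q(E)\ge k-1/8$ contains an $(\iota',\epsilon')$-piece $E'$ with
$Q(E')\ge Q(E)+c$.

The claim implies the lemma. Indeed $|Q|\le C$, so $Q$ can increase by $c$
only a bounded number of times. Working backwards through that many
applications of the claim, we find $\iota_q$ and $\epsilon_q$ such that no
$(\iota_q,\epsilon_q)$-piece has $Q(E)\ge k-1/8$.

To prove the claim we use two small constants $c_1$ and $\theta$, depending
only on $k$ and $q$, which are fixed below. Choose $\eta\le\eta_0$ with
$C_1\eta^{1/k}/\theta\le\iota'$. Choose $\epsilon\le c_1$ with
$3\epsilon/\theta\le\epsilon'$. Finally take $\iota$ very small compared with
all these numbers. Let $m=\mu(E)$ and $s=(2m/\eta)^{1/k}$. Then
$s\,b(E)\le m$, and every point of $E$ is sparse. So Lemma 3.3 cuts
$\mu$-almost all of $E$ into sets $E_j$. We discard those of measure zero,
and we show that
\begin{equation}\label{jump}
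\sum_j\mu(E_j)\,|\Pi(E_j)-\Pi(E)|>c_1m.
\end{equation}

Suppose not. Since $Q(E)\ge k-1/8$, we have $\tr\Pi(E)\ge k-1/4$. Take
$\Gamma$ and $\Gamma'$ as in \eqref{rank} for the matrix $\Pi(E)$. Define a
linear map $\pi:\ell^\infty(N)\to\R^k$ by
$$\pi(x)=(x_{j(1)},\dots,x_{j(q)})\,\Gamma'.$$
Its norm is at most $C$. For $1\le a\le k$, push forward the vector measure
$\sum_\alpha\Gamma_{a\alpha}\sum_{i\in\alpha}S_i\res E$ by $\pi$, and apply
$\pi$ to its values. The resulting vector measures are the rows of a matrix
measure $\mathcal B$ on $\R^k$. Taking divergences row by row, we have
$$\|\dv\mathcal B\|\le C\,b(E),\qquad
\big\|\mathcal B-\pi_*(\Gamma\,\Pi\,\Gamma'\,\mu\res E)\big\|\le C\epsilon m.$$
Keep finitely many of the $E_j$, covering all but $c_1m$ of the measure of
$E$. On each of them we write
$$\Gamma\,\Pi\,\Gamma'=I+\Gamma\big(\Pi-\Pi(E_j)\big)\Gamma'
+\Gamma\big(\Pi(E_j)-\Pi(E)\big)\Gamma'.$$
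This gives a decomposition $\mathcal B=\rho I+\sum_ja_j+h$. Here $\rho$ is a
positive measure of mass between $m/2$ and $m$, carried by the sets
$\pi(E_j)$. The matrix measure $a_j$ has integral zero and is carried by
$\pi(E_j)$, which lies in a ball of radius $Cr_j$. We have
$\sum\|a_j\|\le Cm$. Since \eqref{jump} fails, $\|h\|\le Cc_1m$.

Let $t=c_1m^{1/k}/\iota$. We push these measures forward to the unit torus by
the map $y\mapsto y/t$ modulo $\Z^k$, without changing their values, and we
divide them by the mass of $\rho$. On the torus we have $\sum\|a_j\|\le C$
and
$$\|\dv\mathcal B\|\le C\,t\,b(E)/m\le Cc_1,\qquad\|h\|\le Cc_1.$$
The $k$th powers of the radii of the balls add up to at most
$$C\,t^{-k}\sum_jr_j^k\le C\iota^k/(\eta c_1^k).$$
If $c_1$ is small in terms of $k$ and $q$, and $\iota$ is small enough, these
bounds contradict Lemma 5.1 in the appendix. This proves \eqref{jump}.

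The average of the matrices $\Pi(E_j)$, with weights $\mu(E_j)/m$, is
$\Pi(E)$. So by \eqref{jump} and the Cauchy--Schwarz inequality, the average
of the numbers $Q(E_j)$ is at least $Q(E)+\gamma c_1^2$. Put
$c=\gamma c_1^2/2$. Since $|Q|\le C$, the sets with $Q(E_j)\ge Q(E)+c$ have
total measure at least $\theta m$, for some $\theta=\theta(k,q)>0$. By Lemma
3.3(2), one of them is an $(\iota',\epsilon')$-piece. \endproof

It remains to prove Lemma 3.2. This is the step in which the dimension $N$
disappears.

\proof Choose $\theta=\theta_*$ so that $(100+6(k+1))\theta\le1/16$, and
require $\epsilon_*\le1/64$. Let $E$ be an $(\iota,\epsilon)$-piece with
$\mu(E)=m$. We apply Lemma 3.3 with
$$s=\theta m^{1/k}/\iota,\qquad\eta=(\theta\iota/2C_1)^k.$$
Then $s\,b(E)\le\theta m$, and $\eta\le\eta_0$ if $\iota_*$ is small. If the
sparse points have measure at least $\theta m$, then Lemma 3.3(2) provides an
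$(\iota/2,3\epsilon/\theta)$-piece, and we are done. So we assume that they
have measure less than $\theta m$, and we derive a contradiction.

The number $\eta s^k=(\theta^2/2C_1)^km$ is a fixed fraction of $m$, and
$\nu(E)\le2m$. So a maximal disjoint collection of balls $B(z,6s)$, centered
at points of $E$ which are not sparse, has at most $C(k)$ members. Let
$\mathcal Z$ be the set of their centers. The balls $B(z,12s)$ with
$z\in\mathcal Z$ cover all the points of $E$ which are not sparse.

We put two indices $i$ and $i'$ in the same class if
$$\lfloor z_i/s\rfloor\equiv\lfloor z_{i'}/s\rfloor\pmod{100}
\qquad\text{for every }z\in\mathcal Z.$$
The number of classes is at most $100^{|\mathcal Z|}$, so it is bounded by a
number $q$ depending only on $k$. Choose one index in each class, and write
$j(i)$ for the chosen index in the class of $i$. At each point of $E$ which
is not sparse, $x_i-x_{j(i)}$ lies within $25s$ of a multiple of $100s$.

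Let $\psi$ be a smooth function of period $100s$ with $|\psi|\le100s$ and
$|\psi'|\le2$, such that $\psi'=1$ within $25s$ of each multiple of $100s$.
Put $\varphi_i=\psi(x_i-x_{j(i)})$. By Lemma 2.2(b),
$$k-\tr\Pi=\sum_i\lambda_i\,d(x_i-x_{j(i)})(v_i).$$
If we replace $x_i-x_{j(i)}$ by $\varphi_i$, the right side is unchanged at
the points which are not sparse, and it changes by at most $6(k+1)$ at the
others. The functions $\varphi_i$ are bounded, so we can integrate by parts:
$$\sum_i\int_E\lambda_i\,d\varphi_i(v_i)\,d\mu
=\sum_i(S_i\res E)(d\varphi_i)+\sum_i(e_i\res E)(d\varphi_i)
\le100\,s\,b(E)+4e(E).$$
Altogether,
$$k-\tr\Pi(E)\le6(k+1)\theta+100\theta+4\epsilon\le1/8.$$
If we take $\iota_*\le\iota_q$ and $\epsilon_*\le\epsilon_q$, this
contradicts Lemma 3.1. \endproof

\section{Shrinking families of cycles}

In this section we prove Theorem 3. We first treat families of weighted
surfaces which are continuous in a strong sense, and then we reduce flat
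families to these.

We call a family $V_y$ of weighted surfaces, for $y\in P$, \emph{continuous}
if the surfaces lie in one bounded set and the integral
$\int\varphi(x,T_x)\,d\mu_{V_y}$ is continuous in $y$ for every continuous
function $\varphi$ of a point and a $k$-plane. A family of diffeomorphisms is
continuous if it is continuous in $C^1$ on bounded sets. Applying a
continuous family of diffeomorphisms to a continuous family of surfaces gives
a continuous family of surfaces. The \emph{thin part} of a weighted surface
is the part where the weight is less than 1.

\begin{lemma} Given $k$, $N$ and $m>m'>0$, there are numbers $\delta>0$ and
$\Lambda\ge1$ with the following property. Let $V_y$ be a continuous family
in $\ell^\infty(N)$ such that each $V_y$ has volume at most $m$ and has thin
part of volume at most $\delta$. Then there is a continuous family of
$\Lambda$-Lipschitz diffeomorphisms $\Phi_y$ with
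$$\|\Phi_y(x)-x\|\le C(k)\,m^{1/k},\qquad J(\Phi_yV_y)\le m'.$$
\end{lemma}

\proof Let $L=L(k,N)\ge1$ be the constant in Proposition 3, and let
$\tau\le1/(2L)$ be a small number depending on $k$ and $N$. Put
$m_j=(1-\tau/16)^jm$. Let $j_0$ be the first index with $m_{j_0}\le m'$, and
put $\Lambda=2^{j_0}$. We choose $\delta$ so small that, after any
$\Lambda$-Lipschitz diffeomorphism, the thin part has volume at most
$m'/(100(k+1)L)$.

Suppose that after $j<j_0$ steps we have a continuous family, still called
$V_y$, with $J(V_y)\le m_j$. If $J(V_y)\ge m_j/2$, then the part of $V_y$
with weight at least 1 has volume at least $m_j/3$. Applying Proposition 3 to
that part, we get an $L$-Lipschitz vector field $Y$ with
$\|Y\|_\infty\le C(k)m_j^{1/k}$ and
$$\delta V_y(Y)\le-m_j/6+m_j/100<-m_j/8.$$
By \eqref{firstvar}, the same field satisfies the strict inequality for all
nearby parameters. On the open set where $J(V_y)<m_j/2$ we may use the zero
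field. A partition of unity on $P$ now gives a continuous family of fields
$Y_y$, obeying the same two bounds, such that $\delta V_y(Y_y)\le-m_j/8$
whenever $J(V_y)\ge m_j/2$.

We apply the 2-Lipschitz diffeomorphisms $\mathrm{id}+\tau Y_y$. By
\eqref{taylor}, the new volume is at most
$$\max\big(1-\tau/8,\ 1/2+\tau(k+1)L\big)\,m_j+C(k,N)\tau^2L^2m_j.$$
This is at most $m_{j+1}$ when $\tau$ is small. Let $\Phi_y$ be the
composition of the $j_0$ steps. It moves each point by at most
$$\sum_j\tau\,C(k)\,m_j^{1/k}\le16k\,C(k)\,m^{1/k}.$$
Note that $\tau$ has cancelled from this bound. \endproof

Two cycles which are close in the flat norm need not be close as weighted
surfaces. We will pass from one to the other by exchanging them inside one
small box at a time. There are two difficulties. A small box may contain a
large volume, and we deal with this by crushing such boxes. Also, a
$p$-dimensional simplex has $p+1$ vertices, and mixing their cycles
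carelessly could multiply the volume by $p+1$. We deal with this in
Construction 1 below. Here is the proof of Theorem 3.

\proof Let $p=\dim P$. Put $m=C(k)W$, where $C(k)$ is the constant that
compares $J$ with Hausdorff measure. We take $R$ to be a large multiple of
$m^{1/k}$, with a factor depending only on $k$, so that $R/2$ exceeds
$m^{1/k}$ plus the displacement bound in Lemma 4.1. Choose a pair $(U,U')$ of
finite unions of small lattice cubes with
$$X_{R/2}\subset U\subset X_R,\qquad A_{R/2}\subset U'\subset A_R.$$
Let $\delta_0$ be the constant in (G3) for this pair. We will homotope the
family $u(F)$ in $(U,U')$ to a family in which every cycle has flat norm less
than $\delta_0$. By (G1), (G2) and (G3), this proves the theorem.

\vskip5pt
\emph{The constants.} Choose $m'<m$ so small that every rectifiable $k$-chain
in $U$ with $J$-volume at most $2m'$ has flat norm less than $\delta_0/2$.
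Take $\delta$ and $\Lambda$ from Lemma 4.1, and let $K=K(p,N)$ be the
constant in Construction 1. Choose $\delta',\kappa\in(0,1)$ such that
\begin{equation}\label{choices}
2^NK\delta'\le\delta,\qquad
C(k)\Lambda^k\big(2^NK\delta'+(p+1)\kappa^km\big)\le m'.
\end{equation}
The complex $P$ has arbitrarily fine subdivisions in which each vertex has at
most $d$ neighbors, where $d$ depends only on $P$. For example, one can use
edgewise subdivisions \cite{EG}. Choose $h>0$ with
$2h(d+1)m/\delta'\le m^{1/k}$. The last constant is a number $\epsilon>0$,
which we choose at the end. For the rest of the proof, $C$ denotes a constant
which may depend on everything except $\epsilon$ and the subdivision.

\vskip5pt
\emph{Chains at the vertices.} Subdivide $P$ as above, so finely that $F$
varies by less than $\epsilon$ in the flat norm on each simplex. For each
vertex $v$, choose a Lipschitz chain of volume less than $W$ within flat
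distance $\epsilon$ of $F(v)$. Let $\Sigma_v$ be the image under $u$ of the
part of this chain outside $A$. It is a rectifiable chain with
$J(\Sigma_v)\le m$.

For a rectifiable chain in $u(X)$, we write $|\cdot|'$ for the volume of the
part outside $u(A)$. For each edge $vw$ there is a Lipschitz $(k+1)$-chain
$D_{vw}$ in $u(X)$ with
\begin{equation}\label{edge}
|D_{vw}|'+|\Sigma_v-\Sigma_w-\partial D_{vw}|'\le C\epsilon.
\end{equation}
We put $D_{vv}=0$.

\vskip5pt
\emph{Crushing the heavy cubes.} Divide $\R^N$ into the half-open cubes of
the standard grid of side $h$. Call a cube \emph{heavy} for $v$ if $\Sigma_v$
has $J$-volume greater than $\delta'$ in it. At most $m/\delta'$ cubes are
heavy for each vertex. Let $\Sigma_v^0$ be the weighted surface obtained from
$\Sigma_v$ by deleting its parts in these cubes, and let $\mu_v$ be its
measure. Any box with sides at most $h$ has $\mu_v$-measure at most
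$2^N\delta'$.

For each vertex $v$ and each index $i$, choose a smooth function
$\chi_{v,i}:\R\to[\kappa,1]$. We require it to equal $\kappa$ on the $i$th
projection of every cube which is heavy for $v$ or for a neighbor of $v$, and
to equal 1 outside a set of length $2h(d+1)m/\delta'$. Put
$$\Psi_v(x)_i=\int_0^{x_i}\chi_{v,i}.$$
We define $\Psi_y$ for all $y\in P$ by linear interpolation on each simplex.
These maps form a continuous family of 1-Lipschitz diffeomorphisms with
diagonal derivative. They move points by at most $m^{1/k}$, and they do not
increase $J$. If $y$ lies in a simplex with vertex $w$, then
$d\Psi_y=\kappa I$ on every cube which is heavy for $w$.

\vskip5pt
\emph{The boxes.} For each vertex $v$ we choose a translate of the grid of
side $h$. The grids of the vertices of a simplex $\sigma$ together divide
$\R^N$ into half-open boxes, which we call the $\sigma$-boxes. We count only
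the boxes which meet $u(X)$.

We need the walls of these grids to cut the chains $D_{ww'}$ in small slices.
A vertex $v$ shares a simplex with at most $(d+1)^2$ edges $ww'$. By the
slicing inequality and \eqref{edge}, for at least half of the translates, the
slices of all these chains by all the walls of the grid of $v$ have total
volume at most $C\epsilon$ outside $u(A)$. Also, for almost every joint
choice of the translates, the following holds for each of the chains $D$ and
each box $E$: the chain $\partial(D\res E)-(\partial D)\res E$ is the signed
sum of the restrictions of these slices to the faces of $E$. We make a choice
with both properties. Then, if $vw$ is an edge of $\sigma$ and $E$ is any
union of $\sigma$-boxes,
\begin{equation}\label{slices}
|\partial(D_{vw}\res E)-(\partial D_{vw})\res E|'\le C\epsilon.
\end{equation}

\vskip5pt
\emph{Mixing.} Let $\Omega_\sigma$ be the set of maps $a:u(X)\to\sigma$ which
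are constant on each $\sigma$-box and whose barycentric coordinates $a_w$
satisfy
\begin{equation}\label{budget}
\sum_{w\in\sigma}\int a_w\,d\mu_w\le m.
\end{equation}
This set is a convex polytope, and it contains the constant maps. If
$\sigma'$ is a face of $\sigma$, then $\Omega_{\sigma'}\subset\Omega_\sigma$.
We call a $\sigma$-box \emph{mixed} for $a$ if the value of $a$ on it is not
a vertex.

\begin{construction} (Mixing the cycles of a simplex) There is a constant
$K=K(p,N)$, and there are maps $a(y):u(X)\to P$ depending continuously on
$y\in P$ in the uniform topology, with the following property. If $y$ lies in
the interior of the simplex $\sigma$, then $a(y)$ belongs to $\Omega_\sigma$
and has at most $K$ mixed boxes.
\end{construction}

We postpone the construction and finish the proof. Let $V_y$ be the sum of
the surfaces $\Sigma_w^0$, with their weights multiplied by the functions
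$a_w(y)$. This is a continuous family, and $J(V_y)\le m$ by \eqref{budget}.
Outside the mixed boxes its weight is an integer. So its thin part has volume
at most $2^NK\delta'\le\delta$. The family $\Psi_yV_y$ has the same
properties. We apply Lemma 4.1 to it, and we put $\Theta_y=\Phi_y\circ\Psi_y$.
Then $J(\Theta_yV_y)\le m'$, and $\Theta_y$ is a $\Lambda$-Lipschitz map
which moves points by less than $R/2$.

The maps $(1-t)u+t\,\Theta_y\circ u$, for $0\le t\le1$, take $(X,A)$ into
$(U,U')$. They are uniformly Lipschitz, and they depend continuously on
$(y,t)$ in the uniform topology. By the homotopy formula, applying them to
$F(y)$ gives a flat-continuous homotopy from $u(F)$ to the family
$F'(y)=\Theta_y(u(F(y)))$.

\vskip5pt
\emph{The flat norm.} Fix $y$ in the interior of $\sigma$. Assign each
$\sigma$-box to a vertex of $\sigma$, using the value of $a(y)$ if the box is
not mixed, and any vertex if it is. Let $E_w$ be the union of the boxes
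assigned to $w$, and put
$$\Sigma=\sum_{w\in\sigma}\Sigma_w\res E_w.$$
As a weighted surface, $\Sigma$ is dominated by the sum of three others. The
first is $V_y$. The second consists of the parts of the $\Sigma_w^0\res E_w$
in the mixed boxes, and it has volume at most $2^NK\delta'$. The third
consists of the deleted parts of the chains $\Sigma_w$, and its image under
$\Psi_y$ has volume at most $(p+1)\kappa^km$. By \eqref{choices},
$J(\Theta_y\Sigma)\le2m'$. So $\Theta_y\Sigma$ has flat norm less than
$\delta_0/2$.

Let $v$ be a vertex of $\sigma$. We have
\begin{align*}
\Sigma_v-\Sigma=\sum_{w\in\sigma}\Big[&(\Sigma_v-\Sigma_w-\partial D_{vw})\res E_w
+\partial(D_{vw}\res E_w)\\
&+\big((\partial D_{vw})\res E_w-\partial(D_{vw}\res E_w)\big)\Big].
\end{align*}
The map $\Theta_y$ takes $u(A)$ into $U'$. So by \eqref{edge} and
\eqref{slices}, the chain $\Theta_y(\Sigma_v-\Sigma)$ has flat norm at most
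$C\epsilon$ in $(U,U')$. By the choice of $\Sigma_v$, the chain
$F'(y)-\Theta_y\Sigma_v$ also has flat norm at most $C\epsilon$. Hence
$F'(y)$ has flat norm less than $\delta_0/2+C\epsilon$. Taking $\epsilon$
small finishes the proof. \endproof

We now carry out Construction 1.

\proof The polytope $\Omega_\sigma$ is a product of copies of $\sigma$, one
for each box, cut by the single half-space \eqref{budget}. The number of
mixed boxes is related to its skeleta in two ways.

First, a point of the $r$-skeleton has at most $r+1$ mixed boxes. For suppose
that $a$ has $r+2$ mixed boxes. Each of them gives a line along which $a$ can
move in both directions within the product. In the span of these lines there
is an $(r+1)$-dimensional subspace along which the left side of
\eqref{budget} is constant. So the smallest face of $\Omega_\sigma$
containing $a$ has dimension at least $r+1$.

Second, a point with at most $r$ mixed boxes lies in the $pr$-skeleton.
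Indeed, it lies in a face of the product of dimension at most $pr$, and the
intersection of that face with the half-space is a face of $\Omega_\sigma$.

We define $a(y)$ by induction over the skeleta of $P$. At a vertex $v$ we use
the constant map with value $v$, and we put $K_0=0$. Suppose that $a(y)$ has
been defined on the $(j-1)$-skeleton, with at most $K_{j-1}$ mixed boxes. Let
$\sigma$ be a $j$-simplex. Each box belonging to a face of $\sigma$ is
divided into at most $(p+1)^N$ $\sigma$-boxes. So for $y\in\partial\sigma$,
the point $a(y)$ lies in the $r$-skeleton of $\Omega_\sigma$, where
$$r=p+p(p+1)^NK_{j-1}.$$
The $r$-skeleton of a convex polytope is $(r-1)$-connected, and $r\ge j$. So
we can extend $a$ over $\sigma$ with values in this skeleton. The extension
has at most $K_j=r+1$ mixed boxes. We take $K=K_p$. \endproof

\section{Appendix: A lemma about singular integrals}

In this appendix we prove the lemma used for \eqref{jump}. It is a form of
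Allard's strong constancy lemma \cite{Al}, in which we allow large errors as
long as they have mean zero on small balls.

\begin{lemma} For each $K>0$ there is a constant $c=c(k,K)>0$ with the
following property. Let $B_j$ be finitely many balls in the torus
$\R^k/\Z^k$, with radii $s_j>0$. Let
$$\mathcal B=\rho I+\sum_ja_j+h$$
be a $k\times k$ matrix of finite measures. Suppose that $\rho$ is a
probability measure carried by $\bigcup B_j$, that $a_j$ is carried by $B_j$
and has integral zero, and that $\sum_j\|a_j\|\le K$. Then
$$\|\dv\mathcal B\|+\|h\|+\sum_js_j^k\ge c.$$
\end{lemma}

\proof We convolve with a smooth bump function whose radius is less than
every $s_j$. This makes all the measures smooth, does not increase any norm,
and at worst doubles the radii. Taking the divergence twice and inverting the
Laplacian, we get
$$\rho-1=\Delta^{-1}\dv\dv\mathcal B-\Delta^{-1}\dv\dv h
-\sum_j\Delta^{-1}\dv\dv a_j.$$
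Call the three terms on the right $u_1$, $u_2$ and $u_3$.

We use the following standard facts about the torus; see
\cite[Chapter II]{St}. The operators $\Delta^{-1}\partial_a$ have integrable
kernels. The operators $\Delta^{-1}\partial_a\partial_b$ are of weak type
$(1,1)$, and away from the origin their kernels have gradient at most
$C(k)|y|^{-k-1}$. The first two facts show that the set where $|u_1|\ge1/3$
has measure at most $C(k)\|\dv\mathcal B\|$, and that the set where
$|u_2|\ge1/3$ has measure at most $C(k)\|h\|$.

Let $M\ge4$, and let $\Omega$ be the union of the balls concentric with the
$B_j$ and having radii $Ms_j$. Since $a_j$ has integral zero, the gradient
bound gives
$$\int_{\Omega^c}|\Delta^{-1}\dv\dv a_j|\le C(k)\,\|a_j\|\,s_j
\int_{Ms_j/2}^\infty r^{-2}\,dr\le C(k)\|a_j\|/M.$$
So the part of $\Omega^c$ where $|u_3|\ge1/3$ has measure at most $C(k)K/M$.

On $\Omega^c$ we have $\rho=0$, so one of the three terms has absolute value
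at least $1/3$. Adding up the measures of these sets and of $\Omega$, we get
$$1\le C(k)\Big(M^k\sum_js_j^k+\|\dv\mathcal B\|+\|h\|+K/M\Big).$$
We choose $M$ so that $C(k)K/M\le1/2$, and the lemma follows. \endproof

\end{document}
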